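# Finiteness of Tate–Shafarevich groups for odd two-dimensional Artin twists

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $f$ and $g$ be cuspidal newforms of weights two and one, with levels $N_f,N_g$ and characters $\varepsilon_f,\varepsilon_g$. Let $\rho_g$ be the Artin representation of $g$, and let $L_0\subset\mathbb C$ be a number field containing the coefficients of $f$ and the eigenvalues of $\rho_g$. Let $\mathfrak p\mid p$ be a prime of $L_0$, with completion $L$, valuation ring $\mathcal O$ and uniformizer $\varpi$. The two forms give $L$-linear representations $V_f,V_g$ of $G_{\mathbb Q}$, on which the arithmetic Frobenius $\mathrm{Fr}_\ell$ has traces $a_\ell(f),a_\ell(g)$. Put $V=V_f\otimes V_g$, and let $T\subset V$ be a tensor product of stable lattices.

When $L(f\otimes g,1)\ne0$, the Bloch–Kato Selmer group $\mathrm{Sel}(\mathbb Q,V/T)$ is expected to be finite for every $\mathfrak p$ and zero for almost every $\mathfrak p$.

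Suppose that $f$ corresponds to an elliptic curve $E$, write $\rho=\rho_g$, and assume $L(E,\rho,1)\neq0$. Bertolini, Darmon and Rotger [BDR] proved that the $\rho$-part of the Mordell–Weil group is finite. Kings, Loeffler and Zerbes [KLZ, Theorem 11.7.4] proved finiteness of the Selmer group under several hypotheses. Studnia [St, Theorem B] removed one of these, the coprimality of the conductors. That theorem applies when $E$ has no complex multiplication and:

- $p\nmid 30N_EN_\rho$;
- if $\rho$ is dihedral, the cyclic part of its projective image is not a $p$-group;
- the action of $G_{\mathbb Q}$ on $T_pE$ is surjective;
- $E$ is ordinary at $p$, and $\rho(\mathrm{Fr}_p)$ has distinct eigenvalues modulo $\mathfrak p$.

Loeffler and Zerbes [LZ1, LZ2] extended the method to non-ordinary forms of finite slope. Burungale and Sangiovanni Vincentelli [BS] obtained rank zero results for certain Rankin–Selberg motives from a different Euler system.

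The conditions above exclude a set of primes of positive density. Moreover, if $\rho$ is irreducible at $p$, no twist of $g$ has finite slope. To my knowledge, the following question has remained open, although Kato [Ka2] settled its analogue for Dirichlet characters.

**Question 1** *If $L(E,\rho,1)\ne0$, is the $\rho$-part of the whole Tate–Shafarevich group finite?*

We remove all the hypotheses of [St, Theorem B], and answer Question 1 for curves without complex multiplication.

**Theorem A** *Let $E/\mathbb Q$ be an elliptic curve. Let $\rho$ be an odd irreducible two-dimensional Artin representation with splitting field $K$, realized on an $\mathcal O_{L_0}$-lattice. Assume that $L(E,\rho,1)\ne0$.*

*(i) For every prime $\mathfrak p$, the group $\mathrm{Hom}_{\mathcal O[\mathrm{Gal}(K/\mathbb Q)]}(\rho\otimes\mathcal O,\mathrm{Sel}_{p^\infty}(E/K)\otimes\mathcal O)$ is finite.*

*(ii) If $E$ has no complex multiplication, this group is zero for all but finitely many $\mathfrak p$, and*
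$$\mathrm{Hom}_{\mathcal O_{L_0}[\mathrm{Gal}(K/\mathbb Q)]}\big(\rho,\ \text{Ш}(E/K)\otimes\mathcal O_{L_0}\big)\quad\text{is finite.}$$

Following [St], say that $T$ satisfies (sE) if $T/(\tau-1)T$ is free of rank one for some $\tau\in G_{\mathbb Q(\mu_{p^\infty})}$.

**Theorem B** *Assume that $L(f\otimes g,1)\ne0$.*

*(i) For every $\mathfrak p$, the group $\mathrm{Sel}(\mathbb Q,V/T)$ is finite.*

*(ii) If $f$ has no complex multiplication, this group is zero for all but finitely many of the $\mathfrak p$ at which (sE) holds.*

To state the main ingredient, let $\mathbb Q(\ell)$ be the maximal real $p$-extension of $\mathbb Q$ in $\mathbb Q(\mu_\ell)$. For squarefree $n$, let $\mathbb Q(n)$ be the compositum of the $\mathbb Q(\ell)$ with $\ell\mid n$. Let $S$ be a finite set of primes containing those dividing $pN_fN_g$, and put $P_\ell(X)=\det(1-\ell^{-1}\mathrm{Fr}_\ell X\mid T)$ for $\ell\notin S$.

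**Definition** A *tame Euler system* outside $S$ is a family $z_{\mathbb Q(n)}\in H^1(\mathbb Q(n),T)$, for squarefree $n$ prime to $S$, with $\mathrm{cor}\,z_{\mathbb Q(n\ell)}=P_\ell(\mathrm{Fr}_\ell^{-1})z_{\mathbb Q(n)}$. For $F\subset\mathbb Q(n)$ of conductor $n$, put $z_F=\mathrm{cor}\,z_{\mathbb Q(n)}$. The *singular part* of a local class at $p$ is its image in $H^1(\mathbb Q_p,V)/H^1_f(\mathbb Q_p,V)$.

**Theorem C** *Assume that $L(f\otimes g,1)\ne0$. For every $\mathfrak p$, after enlarging $L$, there is a tame Euler system outside some $S$ such that:*

*(a) the singular part of $z_{\mathbb Q}$ is nonzero;*

*(b) if $p$ splits completely in $F$ and $w\mid p$, the singular part of $z_F$ at $w$ is $\lambda_{F,w}$ times that of $z_{\mathbb Q}$, with $\lambda_{F,w}\in L$.*

*For all but finitely many $\mathfrak p$, one can also arrange that:*

*(c) $S\setminus\{p\}$ is independent of $\mathfrak p$, and every $\lambda_{F,w}$ lies in $\mathcal O$.*

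**Remarks**

(i) Combined with Kolyvagin's theorem, Theorem A shows that $\text{Ш}(E/F)$ is finite when $E$ has no complex multiplication, $F$ is a cubic field of negative discriminant and $L(E/F,1)\ne0$.

(ii) Theorem B(i) covers the weight two counter-examples to Loeffler's question found in [St]. It thus answers, in its Bloch–Kato form, the question that closes the introduction of [St]. We do not prove vanishing at almost all primes when $f$ has complex multiplication, or at primes where (sE) fails.

(iii) The Euler system comes from the Beilinson–Flach elements of [LLZ]. We specialize them along a locally analytic vector of completed cohomology, which need not have finite slope. The existence of this vector rests on work of Pan [Pa] and Colmez [Co]. Its $q$-expansion is a variant of the Kirillov model of Colmez and Wang [CW]. Computing a dual exponential on the Tate curve is an idea of Kato [Ka2]. The divisibility argument in Proposition 4.4 adapts the vanishing of Kolyvagin systems of core rank zero [MR], which Büyükboduk [Bü] used in a similar way.

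## 1. Weight one forms in the cohomology of $Y_1(Np^\infty)$

**Notation** Fix an embedding of $\overline{\mathbb Q}\subset\mathbb C$ into $C=\mathbb C_p$ inducing $\mathfrak p$, so that $L\subset C$. We enlarge $L$ freely. Put $\zeta_M=e^{2\pi i/M}$, and use these roots to trivialize $\mathbb Z_p(1)$ over $\overline{\mathbb Q}$. Let $\omega:G_{\mathbb Q}\to\hat{\mathbb Z}^\times$ be the cyclotomic character and $\omega_p$ its $p$-component. As in [LLZ], $Y_1(M)/\mathbb Q$ classifies elliptic curves with a point of order $M$, and $q$-expansions are taken at $(\mathbb G_m/q^{\mathbb Z},\zeta_M)$.

For $N\ge5$ prime to $p$, put $Y_r=Y_1(Np^r)$ and
$$\mathcal H_N=L\otimes_{\mathbb Z_p}\varprojlim_m\varinjlim_r H^1_c(Y_{r,\overline{\mathbb Q}},\mathbb Z/p^m).$$
This space carries commuting actions of $G_{\mathbb Q}$, of $T_\ell$ for $\ell\nmid Np$, of $U_\ell$ for $\ell\mid Np$, and of $\langle d\rangle$ for $d\in\hat{\mathbb Z}^\times$. The Eichler–Shimura relation reads $\mathrm{Fr}_\ell^{-2}-T_\ell\mathrm{Fr}_\ell^{-1}+\ell\langle\ell\rangle=0$. We write $B_\ell$ for pull-back along $\tau\mapsto\ell\tau$.

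The space $\mathcal H_N$ consists of the vectors fixed by the mirabolic subgroup of $\mathrm{GL}_2(\mathbb Z_p)$ in the completed cohomology $\widetilde H^1_c$ of tame level $\Gamma_1(N)$. We call $x\in\mathcal H_N$ *analytic* if it is a locally analytic vector of $\widetilde H^1_c$. All the operators above preserve analyticity.

We now define $q$-expansions. Let $x=(x_m)$ have coefficients in $\mathbb Z_p$. By Kummer theory, the image of $x_m$ in $H^1$ is represented by a regular function $h_m$ on some $Y_r$, defined over a number field. Its divisor, cusps included, is divisible by $p^m$. The expansion of $h_m$ has bounded denominators, so Weierstrass preparation in $C$ gives
$$h_m(q)=\text{const}\cdot\big(q^{a}Q(q)\big)^{p^m}w_m,\qquad w_m\in\mathbb W:=1+q\mathcal O_C[[q]],\tag{1}$$
with $Q$ a polynomial.

The class of $w_m$ in $\mathbb W/\mathbb W^{p^m}$ depends only on $x_m$. For $y\in\mathbb W$, the powers $y^{p^i}$ tend to $1$ coefficientwise, uniformly in $y$. Hence $w=\lim w_m$ exists, and $w\in w_m\mathbb W^{p^m}$ for every $m$. Put
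$$A(x)=\sum_{n\ge1}a_n(x)q^n=q\,\frac{d}{dq}\log w,$$
and extend $A$ to an $L$-linear map $\mathcal H_N\to C[[q]]$.

Computing norms and pull-backs of $h_m$ on the Tate curve gives
$$a_n(T_\ell x)=a_{n\ell}(x)+\ell\, a_{n/\ell}(\langle\ell\rangle x),\qquad a_n(U_\ell x)=a_{n\ell}(x),\qquad a_n(B_\ell x)=\ell\, a_{n/\ell}(x).\tag{2}$$
For $\sigma\in G_{\mathbb Q}$, the series $\sigma(h_m(q))$ is the expansion of a function representing $\omega_p(\sigma)\langle\omega(\sigma)\rangle\sigma x_m$. Hence
$$\sigma(A(x))=\omega_p(\sigma)A(\langle\omega(\sigma)\rangle\sigma x)\tag{3}$$
for $\sigma\in G_L$. If $x$ has coefficients in $\mathbb Q_p$, this holds for all $\sigma\in G_{\mathbb Q_p}$.

We use the unbounded denominators theorem [CDT, Theorem 1.0.1 and Remark 6.3.1] in the following form. Consider a holomorphic function on the upper half-plane that is invariant under a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$ and meromorphic at the cusps. If its expansion has coefficients in a number field and bounded denominators, then it is invariant under a congruence subgroup.

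**Lemma 1.1** *Let $W\subset\mathcal H_N$ be a subspace stable under $G_{\mathbb Q}$ and the diamond operators. If $A(W)=0$, then $(\sigma-1)^2W=0$ for every $\sigma\in G_{\mathbb Q^{ab}}$.*

*Proof. –* Write $x\in W$ as $\sum\lambda_ix_i$, where $(\lambda_i)$ is a basis of $L/\mathbb Q_p$. By (3) and the stability of $W$, we have $\sum\sigma(\lambda_i)A(x_i)=0$ for all $\sigma\in G_{\mathbb Q_p}$. Thus $A(x_i)=0$. We may therefore assume that $L=\mathbb Q_p$ and that $x=(x_m)$ is integral.

Normalize $h_m$ to have leading coefficient $1$, and let $k$ be its $p^m$-th root with leading coefficient $1$. We check that $k$ has bounded denominators.

- Since $A(x)=0$, we have $w=1$, so $w_m\in\mathbb W^{p^m}$. By (1), $k$ has bounded coefficients in $C$. The same holds for each conjugate $\sigma(k)$, by the stability of $W$. This treats all places above $p$.
- At a place not above $p$, the factorization (1) still holds, and the last factor is automatically a $p^m$-th power of an integral series.
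- At almost all such places $h_m$ is integral, and then so is $k$.

The function $k$ is holomorphic on the upper half-plane and lives on a finite covering of $Y_r$. By [CDT], this covering is dominated by a connected modular curve of full level $M$. That curve and its deck transformations are defined over $\mathbb Q(\mu_M)$. Hence $\sigma\in G_{\mathbb Q^{ab}}$ fixes the image of $x_m$ in $H^1$. It also acts trivially on $\ker(H^1_c\to H^1)$, because the cusps are defined over $\mathbb Q^{ab}$. $\square$

**Proposition 1.2** *After replacing $(f,g)$ by $(f\otimes\eta^{-1},g\otimes\eta)$ for some Dirichlet character $\eta$, there exist $N\geq5$ prime to $p$, a $G_{\mathbb Q}$-embedding $\xi:V_g^*\to\mathcal H_N$ and a nonzero linear map $\delta:V_g^*\to C$ with the following properties.*

*(a) The levels of $f$, $g$ and $g^\flat=\sum_{(n,Np)=1}a_n(g)q^n$ divide $Np^r$ for large $r$.*

*(b) Each $x=\xi(v)$ is analytic, and satisfies $T_\ell x=a_\ell(g)x$ and $\langle d\rangle x=\varepsilon_g(d)d_p^{-1}x$.*

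*(c) $A(\xi(v))=\delta(v)g^\flat$.*

*If $p\nmid N_fN_g$, one may take $\eta=1$ and $N=(N_fN_g)^2$.*

*Proof. –* *Step 1: an analytic eigenvector.* We find $N_1$, a continuous character $\eta$ of $\hat{\mathbb Z}^\times$ and an analytic $x\ne0$ in $\mathcal H_{N_1}$ with
$$T_\ell x=a_\ell(g)\eta(\ell)x,\qquad \ell\langle\ell\rangle x=\varepsilon_g(\ell)\eta(\ell)^2x\qquad(\ell\nmid N_1p).\tag{4}$$
By Eichler–Shimura and Chebotarev, the Galois module generated by any such eigenvector is killed by the characteristic polynomials of $V_g^*\otimes\eta^{-1}$. By [BLR], it is a direct sum of copies of that representation.

*Case 1: $\rho_g|_{G_{\mathbb Q_p}}$ is reducible over $\overline{\mathbb Q}_p$.* Choose $\eta$ of $p$-power conductor such that $\rho_g\otimes\eta$ has an unramified line at $p$. Then $g\otimes\eta$, or a $p$-stabilization of it, is ordinary. Take any $N_1\ge5$ prime to $p$ and divisible by its tame level. This form defines a character of Hida's ordinary Hecke algebra [Hi, Wi].

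That algebra is a quotient of the Hecke algebra acting faithfully on the ordinary part of
$$\mathbb H=\varprojlim_r H^1(Y_{r,\overline{\mathbb Q}},\mathcal O(1)),$$
which is finitely generated over the Iwasawa algebra. Nakayama's lemma and Poincaré duality give $x\ne0$ satisfying (4), with a unit $U_p$-eigenvalue.

Thus $x$ is an eigenvector for the diagonal torus in the ordinary part of $\widetilde H^1_c$. By Emerton's adjunction [Em, Theorem 4.4.6], there is a continuous equivariant map from a unitary principal series to $\widetilde H^1_c$ which sends the standard ordinary vector to $x$. That vector is the characteristic function of $\mathbb Z_p$ in the big cell. It is locally analytic, so $x$ is too.

*Case 2: $\rho_g|_{G_{\mathbb Q_p}}$ is absolutely irreducible.* The eigensystem of $g$ is a point of the completed Hecke algebra, since $g$ is a $p$-adic limit of forms of higher weight. We use two results.

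- The corresponding eigenspace of $\widetilde H^1$ is a nonzero direct sum of copies of a Banach representation $\Pi$. Up to twist, $\Pi$ is attached to $\rho_g|_{G_{\mathbb Q_p}}$ by the $p$-adic local Langlands correspondence [Pa, Corollary 6.3.6].
- The compactly supported part of Colmez's Kirillov model, $\mathrm{LP}_c(\mathbb Q_p^\times,D^-_{\mathrm{dif}})^\Gamma$, embeds in the locally analytic vectors of $\Pi$, equivariantly for the mirabolic group ([Co, §VI.5], [DLB, §§7.3–7.4]; compare [Pa, §6.4]).

Take the Kirillov function supported on $\mathbb Z_p^\times$ whose value at $1$ is a $\Gamma$-eigenvector in $t^{-1}D^+_{\mathrm{dif}}/D^+_{\mathrm{dif}}$. It gives a nonzero locally analytic Hecke eigenvector of $\widetilde H^1$. This vector is fixed by the upper unipotent subgroup of $\mathrm{GL}_2(\mathbb Z_p)$, and is an eigenvector for its diagonal subgroup.

The map $\widetilde H^1_c\to\widetilde H^1$ is onto, because the ramification indices of the cusps in the tower become divisible by every power of $p$. The group $G_{\mathbb Q^{ab}}$ acts trivially on its kernel. So each $\sigma\in G_{\mathbb Q^{ab}}$ gives a continuous map $\sigma-1:\widetilde H^1\to\widetilde H^1_c$, commuting with $\mathrm{GL}_2(\mathbb Q_p)$ and the Hecke operators. As $\rho_g$ is irreducible, one of these maps does not kill our vector. We thus obtain a vector in $\widetilde H^1_c$ with the same properties.

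Translate it by a diagonal matrix away from $p$, so that it is fixed by the upper unipotent subgroup of $\mathrm{GL}_2(\hat{\mathbb Z})$. Then take a nonzero component under the diagonal subgroup. Finally, multiply by a suitable character $\eta\circ\det\in\widetilde H^0$ to make it invariant under the mirabolic subgroup. The result lies in some $\mathcal H_{N_1}$ and satisfies (4).

*Step 2: depletion.* We now have an embedding $\xi_1:V_g^*\otimes\eta^{-1}\to\mathcal H_{N_1}$ with analytic image. Enlarge $N_1$ so that every prime factor of $N_fN_g$ divides $N_1p$.

By Lemma 1.1, $a_n\circ\xi_1\ne0$ for some $n$; otherwise $\rho_g$ would be abelian. Let $n_0$ be the largest divisor of $n$ supported on the primes dividing $N_1p$, and put
$$\xi=\prod_{\ell\mid N_1p}(1-\ell^{-1}B_\ell U_\ell)\circ U_{n_0}\circ\xi_1.$$
This map takes values in $\mathcal H_{N_1^2}$. By (2), $A\circ\xi\ne0$ and
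$$A(\xi(v))=\delta(v)\sum_{(n,N_1p)=1}a_n(g)\eta(n)q^n,\qquad\delta=a_1\circ\xi.$$

By (3), $\sigma(\delta(v))=\eta(\omega(\sigma))\delta(v)$ for $\sigma$ in an open subgroup of $G_L$. Tate's theorem on the invariants of $C(\eta)$ then shows that $\eta$ has finite order. Twisting and enlarging $N$ without adding prime factors gives (a). If $p\nmid N_fN_g$, we are in Case 1 and may take $\eta=1$ and $N_1=N_fN_g$. $\square$

The replacement of $(f,g)$ changes neither $V$ nor $L(f\otimes g,s)$. We make it from now on.

## 2. An explicit reciprocity law

Let $L'/L$ be finite. Let $M_2(M)$ be the space of weight two forms on $Y_1(M)$, viewed as differentials with logarithmic poles. The Hodge–Tate map $H^1(Y_1(M)_{\overline{\mathbb Q}},L(1))\to M_2(M)_C$ and Tate's formula $H^1(L',C)=L'\log\omega_p$ define
$$\exp^*:H^2(Y_1(M)_{L'},L(1))\to H^1\big(L',H^1(Y_1(M)_{\overline{\mathbb Q}},L(1))\big)\to M_2(M)_{L'}.$$
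Up to sign, the second arrow is the dual exponential [Ka1, Chapter II, §1].

We use the weight one Eisenstein series
$$\mathcal E_M=\frac{-1}{2\pi i}\sum_{(a,b)\equiv(0,1)\bmod M}\frac{|a\tau+b|^{-2s}}{a\tau+b}\bigg|_{s=0}=\frac1M\Big(\frac{1+\zeta_M}{2(1-\zeta_M)}+\sum_{i,d\ge1}(\zeta_M^d-\zeta_M^{-d})q^{id}\Big).$$
Fix $c>1$ prime to $6Np$, and put ${}_c\mathcal E_M=(c^2-c\langle c\rangle)\mathcal E_M$. Kato's Siegel units $u_r={}_cg_{0,1/Np^r}$ on $Y_r$ are norm-compatible for $r\ge1$.

Throughout this section, $x\in\mathcal H_N$ is an analytic class with the following properties:

- $G_{L'}$ fixes $x$;
- $\langle d\rangle x=d^{-1}x$ for $d\in1+p^{n_0}\mathbb Z_p$, where $n_0\ge2$;
- $A(x)$ is a $C$-multiple of a classical form of weight one.

Since $H^0_c$ vanishes, each $x_m$ descends uniquely to $H^1_c(Y_{r,L'})$. Taking the limit of $\mathrm{cor}_{Y_r/Y_n}(x_m\cup u_r)$ defines
$$(x\cup u)_n\in H^2(Y_{n,L'},L(1)).$$

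In a suitable basis of the Tate module, the geometric fibre of $\varprojlim Y_r\to Y_n$ is
$$\Sigma_n=\{(a,b):a\in p^n\mathbb Z_p,\ b\in1+p^n\mathbb Z_p\}.$$
The group $\Pi_n=\pi_1(Y_{n,L'})$ acts linearly on it, and the diamond operators act by homotheties. By Shapiro's lemma, $x$ gives a class in $H^1(\Pi_n,C^0(\Sigma_n,L))$, and $(u_r)$ gives a class $\mu\in H^1(\Pi_n,\mathbb Z_p[[\Sigma_n]](1))$. Their cup product, under integration, is $(x\cup u)_n$.

Let $\mathcal A_n$ be the Banach space of functions on $\Sigma_n$ with orthonormal basis $p^{-ni}a^ib^{-i-1}$, $i\ge0$.

**Lemma 2.1** *For large $n$, the class of $x$ is represented by a continuous cocycle $\phi:\Pi_n\to\mathcal A_n$.*

*Proof. –* We work at level $n_0$, with $\Gamma=\Gamma_1(Np^{n_0})$ and $d=1+p^{n_0}$. The operator $\langle d\rangle-d^{-1}$ is surjective on $C^0(\Sigma_{n_0},L)$. Its kernel $\mathcal C$ consists of the homogeneous functions of degree $-1$, which we regard as functions of $t=a/b$. Hence $x$ is represented by a continuous cocycle $\phi$ with values in $\mathcal C$.

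The same operator is bijective on the $\Gamma$-invariant functions, which are the constants. So $H^1(\Gamma,\mathcal C)\to H^1(\Gamma,C^0(\Sigma_{n_0},L))$ is injective.

As a modular symbol, $x$ is a $\Gamma$-equivariant map $\mathrm{Div}^0\,\mathbb P^1(\mathbb Q)\to\mathcal C$. Its values are locally analytic functions, since $x$ is analytic. After changing $\phi$ by a coboundary, we may therefore assume that $\phi(\Gamma)$ consists of locally analytic functions.

For $j\geq n_0$, let $\Lambda_j\subset\mathcal C$ consist of the functions given on each disc $t_0+p^{j+1}\mathbb Z_p$ by an element of $p^{-j}\mathcal O[[(t-t_0)/p^j]]$. These modules are compact and $\Pi_{n_0}$-stable, and they exhaust the locally analytic functions. As $\Gamma$ is finitely generated, $\phi(\Gamma)\subset\Lambda_j$ for some $j$. By continuity, the same holds for the geometric fundamental group.

Choose a geometric element $\gamma$ acting on $\mathcal C$ by the translation $t\mapsto t+p^{n_0}$. For every $\sigma\in\Pi_{n_0}$,
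$$(\gamma-1)\phi(\sigma)=\sigma\phi(\sigma^{-1}\gamma\sigma)-\phi(\gamma)\in\Lambda_j.$$
The operator $\gamma-1$ shifts Mahler coefficients, and $\phi$ is bounded. By Amice's theorem, the Mahler coefficients of $\phi(\sigma)$ therefore decay geometrically, uniformly in $\sigma$. It follows that $\phi$ takes values in a single $\Lambda_{j'}$. For $n>j'$, restriction $\Lambda_{j'}\to\mathcal A_n$ is continuous, which proves the lemma. $\square$

**Proposition 2.2** *For large $n$ and $L'\supset\mu_{Np^n}$, we have, with a universal sign,*
$$\exp^*(x\cup u)_n=\pm A(x)\cdot{}_c\mathcal E_{Np^n}.$$

*Proof. –* Take $n\ge3$ such that Lemma 2.1 holds at level $n-1$, and put $M=Np^n$. It suffices to prove the identity on the annulus $|q|=|p|$.

*Step 1: the Tate curve.* Put $R=L'\langle(q/p)^{\pm1}\rangle$ and $R_C=R\hat\otimes C$. The pair $(\mathbb G_m/q^{\mathbb Z},\zeta_M)$ defines a map $\mathrm{Spec}\,R\to Y_n$. By (3), $A(x)\in R$.

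Let $\mathcal G=\pi_1(\mathrm{Spec}\,R)$, and let $\mathbf B$ be the completed ring of the universal covering. Let $R_\infty$ be the completion of the ring obtained by adjoining $\overline{\mathbb Q}_p$ and all $q^{1/p^r}$ to $R$. Its Galois group is $\mathcal P=\gamma^{\mathbb Z_p}\rtimes G_{L'}$. Let $\nu$ be the Kummer cocycle of $q$, with $\gamma$ chosen so that $\nu(\gamma)=1$.

We use the following standard consequences of almost purity [Sc, §3].

- For a Banach representation $W$ of $\mathcal P$, one has $H^i(\mathcal P,W\hat\otimes R_\infty)=H^i(\mathcal G,W\hat\otimes\mathbf B)$.
- The geometric cohomology of $\mathbf B(1)$ vanishes in degree two and equals $R_C\,dq/q$ in degree one. The Kummer class of a unit $w$ corresponds to $dw/w$, and this identification induces the Hodge–Tate map.

With Tate's normalized traces, these facts give an $R$-linear map $\exp^*_R:H^2(\mathcal G,\mathbf B(1))\to R\,dq/q$. It is compatible with $\exp^*$ and bounded on integral classes, and
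$$\exp^*_R(\log\omega_p\cup w)=\pm\,dw/w.\tag{5}$$

We label by $(a,b)\in\Sigma_n$ the system of points $P_r=\zeta_{Np^r}(\zeta_{p^r}^{b-1}q^{a/p^r})^{1/N}$, where $1/N$ is taken in $\mathbb Z_p$. Then $\mathcal G$ acts through $\mathcal P$, by
$$\sigma(a,b)=(a,\ \omega_p(\sigma)b+\nu(\sigma)a).$$
Define
$$\beta(\sigma)=-\frac1a\log\Big(1-\nu(\sigma)\frac ab\Big)=\sum_{i\ge0}\frac{\nu(\sigma)^{i+1}}{i+1}\,a^ib^{-i-1}\in\mathcal A_{n-1}.$$
Where $a\ne0$, we have
$$\beta(\sigma)=-\frac{\log\omega_p(\sigma)}a-(\sigma-1)\frac{\log b}a.\tag{6}$$
By continuity, $\beta$ is a cocycle.

*Step 2: $\phi=A(x)\beta$ in $H^1(\mathcal G,\mathcal A_n\hat\otimes\mathbf B)$.* Let $h\in\{n-1,n\}$. On $\mathcal A_h$ we have $\gamma=\exp\theta$, where
$$\theta(a^ib^{-i-1})=(i+1)a^{i+1}b^{-i-2},\qquad\|\theta\|\le|p|^2.$$
Decompose $R_\infty$ as the completed sum of the lines $Cq^j$, for $j\in\mathbb Z[1/p]$.

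If $j\notin\mathbb Z$, then $\gamma$ multiplies $q^j$ by a root of unity $\zeta$ with $|\zeta-1|\ge|p|$. So $\gamma-1$ is invertible on $\mathcal A_h\hat\otimes Cq^j$, with inverse bounded uniformly in $j$.

On $\mathcal A_h\hat\otimes R_C$, the operator $\gamma-1$ is $\theta$ times a commuting automorphism, so it is injective. Moreover, every element of $\mathcal A_{n-1}\hat\otimes R_C$ vanishing at $(0,1)$ lies in $(\gamma-1)(\mathcal A_n\hat\otimes R_C)$. Indeed, passing from $n-1$ to $n$ multiplies the $i$-th coordinate by $p^i$, which absorbs the division by $i+1$.

By inflation–restriction, a class in $H^1(\mathcal P,\mathcal A_{n-1}\hat\otimes R_\infty)$ therefore dies at level $n$ if its value at $(0,1)$ vanishes in $H^1(\gamma^{\mathbb Z_p},R_\infty)=R_C$.

The value of $\beta$ at $(0,1)$ is $\nu$, the Kummer class of $q$. The value of $\phi$ is the restriction of $x$ to $(\mathbb G_m/q^{\mathbb Z},(\zeta_{Np^r})_r)$. For a class with coefficients in $\mathbb Z_p$, this restriction is the Kummer class of $w$, by (1). By linearity, the value of $\phi$ is $A(x)\nu$. This proves the claim.

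*Step 3: computation of $\beta\cup\mu$.* Let $e\in\{\pm1,\pm c\}$ and $i\ge1$. If $eP_r$ has a representative $y\in\mathbb G_m$ with $y^{p^{r-n}}=\zeta_M^eq^i$, put $u_r^{e,i}(P_r)=1-y$. Otherwise put $u_r^{e,i}(P_r)=1$.

These units are norm-compatible, since $\prod_{y'^p=y}(1-y')=1-y$. They define a class $\mu^{e,i}$ with values in measures supported on the line $a=Mi/e$. Its total mass is the Kummer class of $1-\zeta_M^eq^i$.

The product formula for Siegel units [Ka2, §1] reads
$$u_r=u_r^0\prod_{e,i}(u_r^{e,i})^{n_e},\qquad n_{\pm1}=c^2,\quad n_{\pm c}=-1.$$
On each geometric component, $u_r^0$ is a constant times a power of $q^{1/p^r}$. Hence the class $\mu^0$ defined by $(u_r^0)$ comes from $\mathrm{Spec}\,L'[q^{\pm1}]$, as does $\beta$. The geometric $H^1$ of this scheme is spanned by the class of $q$. So $\exp_R^*(\beta\cup\mu^0)$ is a constant multiple of $dq/q$.

By (5) and (6),
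$$\exp_R^*(\beta\cup\mu^{e,i})=\mp\frac e{Mi}\,d\log(1-\zeta_M^eq^i)=\pm\frac eM\sum_{d\ge1}\zeta_M^{ed}q^{id}\,\frac{dq}q.$$
We may sum these terms. Indeed, $\beta$ modulo $p^m$ factors through some finite level $r$, and for fixed $r$ and $m$ the tails of the product are $p^m$-th powers. We obtain $\exp_R^*(\beta\cup\mu)=\pm({}_c\mathcal E_M+\lambda)\,dq/q$ for a constant $\lambda$.

By Step 2, $\exp^*(x\cup u)_n=\pm A(x)({}_c\mathcal E_M+\lambda)$. Thus $\lambda A(x)$ is the expansion both of a form of weight two and of a form of weight one. It is therefore zero. $\square$

## 3. The Euler system: proof of Theorem C

Take $N,\xi,\delta$ as in Proposition 1.2, and let $S$ be the set of primes dividing $6cNp$. For almost all $p$, we take $N=(N_fN_g)^2$ and $c=6N+1$.

*Step 1: the classes.* Let $m$ be squarefree and prime to $S$, and put $M=Np^r$. The Beilinson–Flach element ${}_c\Xi_{m,M,j}$ of [LLZ, §2.7] is the push-forward of ${}_cg_{0,1/m^2M}$ along
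$$Y_1(m^2M)_{\mathbb Q(\mu_m)}\to Y_1(M)^2_{\mathbb Q(\mu_m)},\qquad\tau\mapsto(\tau,\tau+j/m).$$
The group $\mathrm{Gal}(\mathbb Q(\mu_m)/\mathbb Q)$ permutes these elements by multiplication on $j\in(\mathbb Z/m)^\times$. They are compatible under push-forward in $r$.

Their étale realizations for $j=1$ give a class with coefficients in $\mathbb H\hat\otimes\mathbb H$. On the first factor we apply the transpose $\mathbb H\to V_g$ of $\xi$. On the second we push forward to level $N_f$ and project to $V_f$. After scaling $\xi$, we obtain classes $y_m\in H^1(\mathbb Q(\mu_m),T)$.

The transposed operators $T'_\ell$ act on the two factors by $a_\ell(g)$ and $a_\ell(f)$. The operators $\langle\ell\rangle^{-1}$ act by $\varepsilon_g(\ell)/\ell$ and $\varepsilon_f(\ell)$. The norm relation [LLZ, Theorem 3.4.1] therefore gives
$$\mathrm{cor}\,y_{m\ell}=-\mathrm{Fr}_\ell\,\widetilde P_\ell(\mathrm{Fr}_\ell^{-1})\,y_m,\qquad\widetilde P_\ell\equiv P_\ell\pmod{(\ell-1)\mathcal O[X]}.$$

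By [LLZ, §7.3] and [Ru, Lemma 9.6.1], there is then a tame Euler system with $z_{\mathbb Q}=y_1$. Each $z_{\mathbb Q(n)}$ is an $\mathcal O[\mathrm{Gal}(\mathbb Q(n)/\mathbb Q)]$-linear combination of the classes $\mathrm{cor}_{\mathbb Q(\mu_m)/\mathbb Q(m)}y_m$ with $m\mid n$.

It is thus enough to prove (a), (b) and (c) for the classes $\mathrm{cor}_{\mathbb Q(\mu_m)/F}\,y_m$, where $F$ is the fixed field of a subgroup $J\subset(\mathbb Z/m)^\times$ containing $p$.

*Step 2: singular parts.* Let $f^*=\sum\overline{a_n(f)}q^n$. Let $t_j$ denote the map $\tau\mapsto\tau+j/m$ to $Y_1(N_f)$. For a coset $J'$ of $J$ and large $n$, let $\Theta(m,J')\in\overline{\mathbb Q}$ be the coefficient of $f^*$ in
$$\sum_{j\in J'}(t_j)_*\big(g^\flat\cdot{}_c\mathcal E_{m^2Np^n}\big).$$

Contract a class in $H^1(\mathbb Q_p,V)$ with $v\in V_g^*$ over a large $L'$, apply $\exp^*$, and take the coefficient of $f^*$. This defines a map
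$$\big(H^1(\mathbb Q_p,V)/H^1_f(\mathbb Q_p,V)\big)\otimes_LC\to\mathrm{Hom}_L(V_g^*,C).$$
It is injective for two reasons. The kernel of the dual exponential is $H^1_g$, which equals $H^1_f$ for Tate modules of abelian varieties. Also, $(V\otimes_LC)^{G_L}\otimes_LC$ injects into $V\otimes_LC$.

By the projection formula, the contraction of ${}_c\Xi_{m,M,j}$ with $x=\xi(v)$ is, up to a universal sign, $(t_j)_*(x\cup u)_n$, formed at tame level $m^2N$. By Proposition 2.2, the localization of $\mathrm{cor}\,y_m$ at a place above $p$ therefore maps to $\pm\Theta(m,J')\,\delta$, for some coset $J'$.

Write $\Theta(1)$ for the value at $m=1$. Since $\delta\neq0$, parts (a) and (b) will follow from $\Theta(1)\ne0$, with $\lambda_{F,w}=\Theta(m,J')/\Theta(1)$.

*Step 3: the Rankin–Selberg integral.* Let $h$ be a cusp form of weight two and character $\psi$, and let $g'$ be a cusp form of weight one and character $\varepsilon_g$, both of level $M'$. Unfolding gives
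$$\int_{Y_1(M')}\bar h\,g'\,{}_c\mathcal E_{M'}\,dx\,dy=\frac{c^2-c\,\psi(c)\varepsilon_g(c)^{-1}}{-8\pi^2i}\Big[L^{(M')}(\bar\psi\varepsilon_g,2s-1)\sum_{n\ge1}\frac{\overline{a_n(h)}a_n(g')}{n^s}\Big]_{s=1}.\tag{7}$$
For $h=f^*$ and $g'=g^\flat$, the bracket is $L(f\otimes g,1)$ with the Euler factors at $Np$ removed. Removing them multiplies by terms $1-\alpha/\ell$ with $|\alpha|\le\sqrt\ell$, which are nonzero. As $c>1$, we get $\Theta(1)\ne0$.

*Step 4: integrality.* Assume $p\nmid6cN_fN_g$. Define $\Theta_0(m,J')$ like $\Theta(m,J')$, but at level $m^2N$ and with $\sum_{(n,N)=1}a_n(g)q^n$ in place of $g^\flat$. Up to the same Petersson norm, both numbers are integrals (7) against
$$h=\sum_{j\in J'}f^*(\tau+j/m).$$

The operator $\langle d\rangle$ sends $f^*(\tau+j/m)$ to $\bar\varepsilon_f(d)f^*(\tau+jd^2/m)$. Since $pJ'=J'$, it follows that $\langle p\rangle h=\bar\varepsilon_f(p)h$. The $q$-expansion then shows that $T_ph=\overline{a_p(f)}h$.

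The same relations hold for each component of $h$ under the diamond operators. For each component, the series (7) at level $m^2N$ thus has Euler factor $P_p(p^{1-s})^{-1}$ at $p$, where $P_p(p^{1-s})^{-1}$ denotes the local factor of $L(f\otimes g,s)$. Passing to $g^\flat$ and level $m^2Np^n$ removes exactly this factor. Hence
$$\Theta(m,J')/\Theta(1)=\Theta_0(m,J')/\Theta_0(1).$$

The forms defining $\Theta_0(m,J')$ have expansions in $\overline{\mathbb Z}[1/2mN][[q]]$, and $t_j$ is finite étale over $\mathbb Z[\mu_m,1/mN]$. By the $q$-expansion principle, their traces have expansions in the same ring. Projection to $f^*$ at level $N_f$ introduces a denominator depending only on $f$. Finally, $\Theta_0(1)$ is a nonzero algebraic number independent of $\mathfrak p$. This proves (c). $\square$

## 4. Bounding Selmer groups: proof of Theorems A and B

The representation $V^*(1)$ is attached to the complex conjugate pair $(f^*,g^*)$. Both the non-vanishing of the $L$-value and condition (sE) are preserved under this exchange. So it suffices to study $\mathrm{Sel}(\mathbb Q,V^*(1)/T^*(1))$.

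Over the splitting field of $\rho_g$, both $V$ and $V^*(1)$ are summands of the Tate module of a fixed abelian variety, tensored with $L$. An abelian variety has finite torsion over each non-archimedean local field. With local duality, this has three consequences:

- $V$ and $V^*(1)$ have no invariants over any such field;
- their local $H^1$ vanishes away from $p$;
- for fixed $\ell$, one has $H^1(\mathbb Q_\ell,T/\varpi)=0$ for almost all $\mathfrak p$.

**Notation** Let $G_0=G_{\mathbb Q(\mu_{p^\infty},\,p^{1/p^\infty})}$. Let $G_1\subset G_0$ be the subgroup acting trivially on $V_f$ and $V_g$.

**Lemma 4.1** *Some $\sigma_0\in G_0$ acts on $V$ as $\exp X$ with $X$ invertible. Restriction to $G_1$ is injective on $H^1(\mathbb Q,V)$ and on $H^1(\mathbb Q,V^*(1))$.*

*Proof. –* Consider the Lie algebra of the image of $G_{\mathbb Q(\mu_{p^\infty})}$ in $\mathrm{GL}(V_f)$. It spans $\mathfrak{sl}_2$, or a Cartan subalgebra of it if $f$ has complex multiplication [Ri]. As a Galois module it is pure of weight zero, so it has no quotient $\mathbb Q_p(1)$. The image of $G_0$ therefore has the same Lie algebra. Exponentiating a small invertible element gives $\sigma_0$, which we may take trivial on $V_g$.

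Let $G_2$ be the kernel of $G_{\mathbb Q}$ on $V_f\oplus V_g\oplus\mathbb Q_p(1)$. By Bogomolov's theorem on homotheties [Bo], a central element of $G_{\mathbb Q}/G_2$ acts on $V$ and $V^*(1)$ by a scalar different from $1$. So the cohomology of $G_{\mathbb Q}/G_2$ with these coefficients vanishes. The group $G_2/G_1$ embeds in $\mathbb Z_p(1)$, so by weights it has no nonzero equivariant map to $V$ or $V^*(1)$. Inflation–restriction concludes. $\square$

We now recall the derivative construction [Ru, §4.4, Theorems 4.5.1 and 4.5.4]. We use the variant of [Ru, §9.1, condition (ii′)(b)], which needs no $\mathbb Z_p$-extension. It has three hypotheses, all verified above: the classes are finite away from $p$; $T^{G_{\mathbb Q}}=0$; and some element of $G_{\mathbb Q(\mu_{p^\infty})}$ has no nonzero fixed vector in $T$.

Given $e$ and $k$, call $\ell\notin S$ a *$k$-prime* if $p^{k+e}$ divides $\ell-1$ and $P_\ell(1)$, and $p$ is a $p^k$-th power modulo $\ell$. Let $F_\ell\subset\mathbb Q(\ell)$ be the subfield of degree $p^k$, and choose a generator $\sigma_\ell$ of its Galois group. For a squarefree product $n$ of $k$-primes, let $F_n$ be the compositum of the $F_\ell$, and put $D_n=\prod_{\ell\mid n}\sum_{i=0}^{p^k-1}i\sigma_\ell^i$. The prime $p$ splits completely in $F_n$.

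**Proposition 4.2** (Kolyvagin, Rubin) *For a suitable $e\geq1$ independent of $k$, there are classes $\kappa_n\in H^1(\mathbb Q,T/p^k)$ with the following properties.*

*(a) $\kappa_1$ is the image of $z_{\mathbb Q}$. The class $\mathrm{res}_{F_n}\kappa_n-D_nz_{F_n}$ is killed by the exponent of $H^0(\mathbb Q,V/T)$, which divides $p^e$.*

*(b) $\kappa_n$ is unramified outside $S$ and $n$.*

*(c) For $\ell\mid n$, write $P_\ell(X)\equiv(X-1)Q_\ell(X)$ modulo $p^k$. On a suitable generator of tame inertia at $\ell$, the class $\kappa_n$ takes the value $Q_\ell(\mathrm{Fr}_\ell^{-1})\kappa_{n/\ell}(\mathrm{Fr}_\ell)$.*

Rubin states (a) as an equality over $\mathbb Q(n)$. Modulo $p^k$, his derivative operator is $D_n$ times the norm to $F_n$. Our form follows by inflation–restriction, since $H^0(\mathbb Q(n),V/T)=H^0(\mathbb Q,V/T)$.

**Proposition 4.3** *If $L(f\otimes g,1)\neq0$, then $H^1_f(\mathbb Q,V^*(1))=0$ for every $\mathfrak p$.*

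*Proof. –* If $V$ is not absolutely irreducible, then $f$ and $g$ have complex multiplication by the same field. In that case $V=V_{f_1}\oplus V_{f_2}$, for weight two newforms with $L(f_i,1)\ne0$, and Kato's theorem [Ka2, Theorem 14.2] gives the result. So assume that $V$ is absolutely irreducible.

Put $z=z_{\mathbb Q}$, and suppose that $s\in H^1_f(\mathbb Q,V^*(1))$ is nonzero. After scaling, $s$ is integral, and trivial at $\infty$ and at the primes of $S\setminus\{p\}$. We fix integral cocycles for $z$ and $s$.

Global reciprocity gives $\langle z,s\rangle_p=0$. By Theorem C(b), $s$ is then orthogonal to every localization of $z_{F_\ell}$ above $p$. Hence $p^e\langle\kappa_\ell,s\rangle_p=0$ for each $k$-prime $\ell$. Reciprocity for $\kappa_\ell$ now gives
$$p^e\big\langle Q_\ell(\mathrm{Fr}_\ell^{-1})z(\mathrm{Fr}_\ell),\,s(\mathrm{Fr}_\ell)\big\rangle\equiv0\pmod{p^k}.\tag{8}$$

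Let $\sigma\in G_0$ be such that $\Delta=\det(1-\sigma\mid V)$ is nonzero and divisible by $p^{e+1}$. Take $k$ maximal with $p^{k+e}\mid\Delta$. Any prime $\ell\notin S$ with Frobenius close enough to $\sigma$ is a $k$-prime. By Cayley–Hamilton, $Q_\ell(\mathrm{Fr}_\ell^{-1})\equiv\Delta(1-\sigma^{-1})^{-1}$ modulo $p^k$. So (8) yields
$$b(\sigma):=\big\langle(1-\sigma^{-1})^{-1}z(\sigma),\,s(\sigma)\big\rangle\in p^{-2e-1}\mathcal O.$$

For $h\in G_1$, it follows that
$$2\big\langle(1-\sigma^{-1})^{-1}z(h),\,s(h)\big\rangle=b(h\sigma)+b(h^{-1}\sigma)-2b(\sigma)\in p^{-2e-1}\mathcal O.$$
Take $\sigma=\sigma_0^{p^a}$, multiply by $p^a$ and let $a\to\infty$. We obtain $\langle X^{-1}z(h),s(h)\rangle=0$ for all $h\in G_1$.

The pairs $(z(h),s(h))$ form a subgroup of $V\oplus V^*(1)$. By polarization, the nonzero quadratic form $(v,v')\mapsto\langle X^{-1}v,v'\rangle$ vanishes on its $L$-span. This span is therefore a proper subrepresentation. It is killed by a nonzero equivariant map $(\varphi_1,\varphi_2)$ to $V$ or to $V^*(1)$.

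By Lemma 4.1, $\varphi_1(z)+\varphi_2(s)=0$. If $\varphi_1\ne0$, it is an isomorphism, so $z$ lies in $H^1_f$ at $p$. This contradicts Theorem C(a). If $\varphi_1=0$, then $s=0$, which is again a contradiction. $\square$

This proves Theorem B(i). For part (ii), we cannot assume that $z_{\mathbb Q}$ is nonzero modulo $\varpi$, even for large $p$. We use Theorem C(c) to show that all the derivative classes are at least as divisible as the singular part of $z_{\mathbb Q}$.

**Proposition 4.4** *Assume that $L(f\otimes g,1)\neq0$ and that $f$ has no complex multiplication. Then $\mathrm{Sel}(\mathbb Q,V^*(1)/T^*(1))=0$ for all but finitely many $\mathfrak p$ satisfying (sE).*

*Proof. –* Put $\bar T=T/\varpi$. Let $G$ be the image of $G_{\mathbb Q(\mu_{p^\infty})}$ in $\mathrm{Aut}(T)$. By [St, Propositions 2.1 and 2.4] and the remarks at the start of this section, we may discard finitely many $\mathfrak p$ and assume the following:

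- $p>5$ and Theorem C(c) holds;
- $\bar T$ is absolutely irreducible;
- $H^1(\mathbb Q_\ell,\bar T)=0$ for $\ell\in S\setminus\{p\}$;
- $G$ contains $\mathrm{SL}_2(\mathcal O')\otimes1$ with index prime to $p$, where $\mathcal O'$ is the valuation ring of a finite extension of $\mathbb Q_p$.

In particular, $-1\in G$, and $G$ has no nontrivial quotient that is a $p$-group.

Let $H_f$ be the inverse image of $H^1_f(\mathbb Q_p,V)$ in $H^1(\mathbb Q_p,T)$. Write $\mathrm{loc}_p\,z_{\mathbb Q}\equiv\varpi^ty_0$ modulo $H_f$, with $y_0$ primitive in the free module $H^1(\mathbb Q_p,T)/H_f$. Fix $k>t$, and fix $\tau$ as in (sE).

Call a squarefree product $n$ of $k$-primes *admissible* if each $\ell\mid n$ splits completely in $F_{n/\ell}$ and has Frobenius conjugate to $\tau$ on $T/p^k$.

*Step 1: choosing primes.* Let $n$ be admissible, and let $y\in H^1(\mathbb Q,\bar T)$ and $s\in H^1(\mathbb Q,\bar T^*(1))$ be nonzero. We claim that there is a prime $\ell$ such that $n\ell$ is admissible, and $y,s$ are unramified and nonzero at $\ell$.

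Let $\Omega$ be the maximal abelian pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$. It contains $F_n$ and the $p$-power roots of all rational numbers. The group $G_\Omega$ surjects onto $G$, so we may take $\tau\in G_\Omega$.

Let $G_3$ be the kernel of $G_\Omega$ on $T$. An element of $G_\Omega$ acting by $-1$ is central in $G_{\mathbb Q}/G_3$, so $y$ and $s$ have nonzero restrictions to $G_3$. By irreducibility, their images span $\bar T$ and $\bar T^*(1)$.

The set of $h\in G_3$ with $y(h\tau)\in(\tau-1)\bar T$ is thus empty or a coset of a subgroup of index at least $p$. The same holds for $s$. These two sets cannot cover $G_3$. For $h$ outside them, any large prime with Frobenius close to $h\tau$ proves the claim.

*Step 2: leading terms.* Let $j\le t$ be maximal such that $\kappa_n$ vanishes in $H^1(\mathbb Q,T/\varpi^j)$ for every admissible $n$. Then $\kappa_n$ modulo $\varpi^{j+1}$ comes from a unique $\bar\kappa_n\in H^1(\mathbb Q,\bar T)$, under the map $\iota:\bar T\to T/\varpi^{j+1}$ given by multiplication by $\varpi^j$.

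Define local conditions $\mathcal F(n)$ on $\bar T$ as follows:

- at $p$, the image $\mathcal F_p$ of $H_f$;
- at $\ell\mid n$, the line of classes that vanish over the completion of $F_\ell$;
- at the other primes, the unramified classes.

We check these conditions for $\bar\kappa_n$. Away from $pn$, they follow from Proposition 4.2(b) and our assumption on $S$.

Let $\ell\mid n$. By (sE), $\tau-1$ has elementary divisors $1,1,1,0$. So $\iota$ is injective on $H^1$, both over $\mathbb Q_\ell$ and over the completion of $F_\ell$. The class $z_{F_n}$ is unramified above $\ell$, as is every class with coefficients in $T$. Hence $D_\ell$ acts on its localizations by $p^k(p^k-1)/2\equiv0$. Since $\ell$ splits in $F_{n/\ell}$, Proposition 4.2(a) shows that $\bar\kappa_n$ satisfies the condition at $\ell$.

Moreover, $Q_\ell(\tau^{-1})$ maps the $\tau$-coinvariants of $T/\varpi^{j+1}$ isomorphically onto its $\tau$-invariants [MR, Lemma 1.2.3]. By Proposition 4.2(c),
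$$\bar\kappa_n\text{ is ramified at }\ell\iff\mathrm{loc}_\ell\,\bar\kappa_{n/\ell}\ne0.\tag{9}$$

At $p$, Theorem C(c) and Proposition 4.2(a) show that $\kappa_n$ is the reduction of some $y\in\varpi^t\mathcal Oy_0+H_f$. As it vanishes modulo $\varpi^j$, we can write $y=\varpi^jy'$ with $y'\in\varpi^{t-j}\mathcal Oy_0+H_f$. The kernel of $\iota$ on $H^1(\mathbb Q_p,\bar T)$ comes from torsion classes of $H^1(\mathbb Q_p,T)$, so it lies in $\mathcal F_p$. Therefore
$$\mathrm{loc}_p\,\bar\kappa_n\in\mathcal F_p+\varpi^{t-j}\mathcal O\,\bar y_0,\qquad\mathrm{loc}_p\,\bar\kappa_1\equiv\varpi^{t-j}\bar y_0\pmod{\mathcal F_p}.\tag{10}$$

*Step 3: $j=t$.* Suppose that $j<t$. Then some $\bar\kappa_n$ is nonzero, and by (10) it lies in the Selmer group of $\mathcal F(n)$.

The condition $\mathcal F_p$ has dimension $2+\dim H^0(\mathbb Q_p,\bar T)$. At every other finite place, the condition has the same dimension as $H^0$. Also, $\dim H^0(\mathbb R,\bar T)=2$. By the Greenberg–Wiles formula, the Selmer group of $\mathcal F(n)$ and its dual Selmer group have equal dimensions. So the latter contains some $s\ne0$.

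Choose $\ell$ by Step 1 for the pair $(\bar\kappa_n,s)$. The local pairing of $\bar\kappa_{n\ell}$ with $s$ vanishes away from $\ell$, and it is nonzero at $\ell$ by (9). This contradicts reciprocity.

*Step 4: conclusion.* Since $j=t$, (10) gives $\mathrm{loc}_p\,\bar\kappa_1\equiv\bar y_0\not\equiv0$ modulo $\mathcal F_p$. Suppose that $s\ne0$ lies in the dual Selmer group of $\mathcal F(1)$. Reciprocity with $\bar\kappa_1$ shows that $s$ is orthogonal to $\bar y_0$ at $p$.

Choose $\ell$ by Step 1 for the pair $(\bar\kappa_1,s)$. By (9) and (10), $\bar\kappa_\ell$ and $s$ pair nontrivially at $\ell$ and nowhere else, which is again a contradiction. So the dual Selmer group of $\mathcal F(1)$ is zero. This group is $\mathrm{Sel}(\mathbb Q,V^*(1)/T^*(1))[\varpi]$, and the proposition follows. $\square$

This completes the proof of Theorem B.

*Proof of Theorem A. –* By the modularity theorems [BCDT, KW], $E$ and $\rho$ correspond to newforms $f$ and $g$, and
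$$V^*(1)/T^*(1)=E[p^\infty]\otimes\rho^*.$$
The group in (i) is $\mathrm{Sel}(K,E[p^\infty]\otimes\rho^*)^{\mathrm{Gal}(K/\mathbb Q)}$, which is cofinitely generated. By corestriction and restriction, multiplication by $[K:\mathbb Q]$ on it factors through the Selmer group over $\mathbb Q$. So (i) follows from Proposition 4.3.

If $E$ has no complex multiplication, then (sE) holds for almost all $\mathfrak p$ by [St, Theorem A], since $f$ has no inner twist. Proposition 4.4 then gives the vanishing in (ii).

Finally, $\mathrm{Sel}_{p^\infty}(E/K)$ surjects onto $\text{Ш}(E/K)[p^\infty]$. On $\rho$-parts, the cokernel of this map is cofinitely generated and killed by $[K:\mathbb Q]$. Thus every $\mathfrak p$-primary component of the $\rho$-part of $\text{Ш}(E/K)$ is finite, and almost all of them vanish. $\square$
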